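# Exotic fibrations of round spheres by great spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth fibrations of round spheres by great circles, and by great 3-spheres, that no diffeomorphism carries to a Hopf fibration. For a set of $n$ of density one, $S^{2n+1}$ has a great circle fibration whose base is not diffeomorphic to $\mathbb{CP}^n$, and the number of diffeomorphism types of bases is unbounded. This disproves Yang's conjecture on great circle fibrations. It also shows that the Gluck–Warner deformation theorem fails in high dimensions, and that there are proper elliptic equations for pseudoholomorphic curves that cannot be deformed to the Cauchy–Riemann equations.

## 1. Introduction

A *great sphere fibration* is a smooth fibre bundle whose total space is a round sphere and whose fibres are great subspheres. Two such fibrations are *smoothly* (or *topologically*) *equivalent* if a diffeomorphism (or homeomorphism) carries the fibres of one to the fibres of the other. Three basic questions go back to Gluck, Warner and Yang [GW, GWY]; see Harrison's survey [Har].

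1. Is every great sphere fibration equivalent to a Hopf fibration?
2. Can it be deformed to a Hopf fibration through great sphere fibrations?
3. Does the space of great sphere fibrations deformation retract to the Hopf fibrations?

**Previous results.** Gluck and Warner [GW] answered all three questions positively for $S^3$. Gluck, Warner and Yang [GWY] proved topological equivalence for great 3-sphere fibrations of $S^7$ and great 7-sphere fibrations of $S^{15}$. Cahn, Gluck and Nuchi [CGN] proved an infinitesimal version of (3) for great circles in all dimensions.

Yang conjectured that every great circle fibration is smoothly equivalent to the Hopf fibration. Proofs were published by Yang [Y] and McKay [M2], and the statement is used in McKay's *Analogues of complex geometry* [M1]. Both proofs are flawed, as the revised version of [M3] explains; the gap in Yang's was found by Ballmann and Grove. The revised version of [M2] treats only "nondegenerate" fibrations.

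Recently Song [So] proved that a fibration is a Hopf fibration under a holomorphicity hypothesis. The announced proof of the Blaschke conjecture [O] covers the fibrations that come from Blaschke manifolds. To my knowledge, no great sphere fibration inequivalent to a Hopf fibration was known.

**New results.** In the smooth category, all three questions have negative answers.

**Theorem A.** *Let $p\ge5$ be prime. For all sufficiently large $t$ and every $n$ with*
$$(p^2-1)t-p\le n\le (p^2-1)t-3,$$
*the sphere $S^{2n+1}$ has at least $(p+1)/2$ great circle fibrations with pairwise non-diffeomorphic bases. Consequently, for every $R$, the set of $n$ for which $S^{2n+1}$ has at least $R$ such fibrations has natural density one.*

For example, Yang's conjecture fails for all large $n\equiv19,20,21\pmod{24}$.

**Theorem B.** *For all sufficiently large $n\equiv10\pmod{36}$, the sphere $S^{4n+3}$ has a fibration by great 3-spheres that is not smoothly equivalent to the Hopf fibration.*

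The examples are topologically equivalent to the Hopf fibration, and can be taken arbitrarily $C^0$-close to it.

Regard a great sphere fibration as a submanifold of a Grassmannian, and use the $C^1$ or $C^\infty$ topology. Nearby submanifolds are diffeomorphic and have isomorphic tautological bundles, so the smooth equivalence class is locally constant. Thus Theorems A and B also answer (2) and (3).

The paper [M1] shows that, among proper analogues of complex geometry, only theories of curves are flexible. Call a closed connected submanifold $E$ of the Grassmannian of oriented 2-planes in $V=\mathbb R^{2n+2}$ a *proper elliptic system* if it has codimension $2n$ and no tangent space $T_PE\subset\operatorname{Hom}(P,V/P)$ contains a map of rank one. Requiring the tangent planes of a surface to lie in $E$ is then a determined elliptic equation. The Cauchy–Riemann equations are the case $E=\mathbb{CP}^n$.

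Ellipticity says exactly that the tautological circle bundle of $E$ maps to $S^{2n+1}$ by a local diffeomorphism, hence by a diffeomorphism. So proper elliptic systems are the same as oriented great circle fibrations. Since our examples are $C^0$-close to the Hopf fibration, we obtain the following.

**Corollary C.** *For a set of $n$ of density one, there is a proper elliptic system for surfaces in $\mathbb R^{2n+2}$ that is tamed by the standard symplectic form but cannot be deformed to the Cauchy–Riemann equations through proper elliptic systems.*

**Method and credit.** The main new ingredient is Theorem 2. It converts a compact family of diffeomorphisms of a disc into great sphere fibrations, at the cost of a number of extra dimensions that depends only on that family. Its proof uses a nonlinear form of the Atiyah–Bott linearization trick [AB].

Periodicity in stable homotopy theory then lets one compact family produce exotic spheres of arbitrarily large dimension, so the extra dimensions are eventually available. The idea of placing periodic families in the diffeomorphism group of a fixed disc comes from Crowley, Schick and Steimle [CS, CSS], following Burghelea and Lashof [BL].

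Hou, Kong and Xu [HKX] proved, using stable cohomotopy at height two, that $\mathbb{CP}^n$ has an exotic smooth structure for a set of $n$ of density one. Their result suggested the density statement above, and Sections 4 and 6 may overlap with their work. What is new here is the realization of exotic structures by great spheres.

**Limitations.** I do not settle topological equivalence in general, or smooth equivalence for great 7-sphere fibrations of $S^{15}$. The proof gives no explicit bound for the first exotic dimension.

## 2. Straightening a family of diffeomorphisms

Let $\mathbb K$ be $\mathbb C$ or $\mathbb H$, and let $k=\dim_{\mathbb R}\mathbb K$. Scalars act on the right. Write $\langle u,v\rangle=\sum\bar u_iv_i$ and $u\cdot v=\operatorname{Re}\langle u,v\rangle$. For $c,r\ge1$, put
$$U=\mathbb K^{c+1},\qquad B=\mathbb{KP}^c,\qquad V=U\oplus\mathbb K^r,\qquad n=c+r.$$
Let $P\to B$ be the tautological bundle, with fibres $P_z\subset U$. Let $h:S(U)\to B$ be the Hopf map, and $\bar h:\mathbb{RP}(U)\to B$ the induced map.

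Let $N=P^{\oplus r}$, regarded as a real vector bundle. For $v\in P_z$, define
$$M_0(v):N_z\to\mathbb K^r,\qquad M_0(v)y=(\langle y_1,v\rangle,\dots,\langle y_r,v\rangle).$$
This is invertible when $v\neq0$. For fixed $y$, the graph of $v\mapsto M_0(v)y$ is a $\mathbb K$-line in $V$. We thereby identify $N$ with the complement of $\mathbb{KP}^{r-1}=\mathbb P(0\oplus\mathbb K^r)$ in $\mathbb{KP}^n$.

**Lemma 1.** *Let $E\to B$ be a submersion that is identified with $N\to B$ outside compact sets. Let $X=E\cup\mathbb{KP}^{r-1}$ be the resulting closed manifold. Suppose that a smooth map $\Gamma:E\to\operatorname{Hom}_{\mathbb R}(P,\mathbb K^r)$ over $B$ satisfies:*

- *$\Gamma(y)v=M_0(v)y$ outside a compact set;*
- *for each unit vector $v\in P_z$, the map $e\mapsto\Gamma(e)v$ is a local diffeomorphism $E_z\to\mathbb K^r$.*

*Then the graphs of the maps $\Gamma(e)$, together with the $\mathbb K$-lines in $0\oplus\mathbb K^r$, define a great sphere fibration of $S(V)$ with base $X$.*

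*Proof.* These planes form a smooth subbundle $\xi\subset X\times V$. Consider the evaluation map $\xi\setminus0\to V\setminus0$. Near $\mathbb{KP}^{r-1}$ it is that of the Hopf fibration. Over $E$ it is
$$(e,v)\mapsto(v,\Gamma(e)v).$$
This is a map of submersions over $P\setminus0=U\setminus0$, and is a local diffeomorphism on each fibre. So evaluation is a local diffeomorphism everywhere.

It follows that $S(\xi)\to S(V)$ is a covering. A unit vector in $0\oplus\mathbb K^r$ has exactly one preimage, so the covering is a diffeomorphism. ∎

Let $\mathcal D_d$ be the group of diffeomorphisms of $\mathbb R^d$ that are the identity on $\{|x|\ge1\}$. A *$\mathcal D_d$-bundle* is a smooth $\mathbb R^d$-bundle with this structure group.

A **twisting datum** over $B$ consists of:

- a compact manifold $Y$, possibly with boundary, with an interior base point $y_0$ and an open neighbourhood $Y_0$ of it;
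- a $\mathcal D_d$-bundle $\mathcal E\to B\times Y$, trivialized over $B\times Y_0$;
- a trivialization of the pullback of $\mathcal E$ to $\mathbb{RP}(U)\times Y$ that extends the given one over $\mathbb{RP}(U)\times Y_0$.

The last item is a smooth family of diffeomorphisms
$$\varphi_v:\mathcal E_{z,y}\to\mathbb R^d,\qquad v\in S(P_z),\qquad \varphi_{-v}=\varphi_v.$$
The *standard part* of $\mathcal E$ consists of the points with $|x|>1$ and the points over $B\times Y_0$. There the fibre coordinate $x$ is well defined and $\varphi_v=x$. The complement of the standard part is compact.

Suppose we are given a splitting $N=Z\oplus\underline{\mathbb R}^d$ and a smooth map $f:Z\to Y$ equal to $y_0$ outside a compact set. Let $E_f\to Z$ be the pullback of $\mathcal E$ by $(\mathrm{pr},f):Z\to B\times Y$. Outside a compact set, $E_f$ is identified with $Z\times\mathbb R^d=N$. Put
$$X_f=E_f\cup\mathbb{KP}^{r-1}.$$

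**Theorem 2 (straightening).** *For each twisting datum there is an $r_0$ with the following property. For every $r\ge r_0$ there is a splitting $N=Z\oplus\underline{\mathbb R}^d$ such that, for every $f$ as above, $X_f$ is the base of a fibration of $S(V)$ by great $(k-1)$-spheres.*

The essential point is that $r_0$ does not depend on $f$.

*Proof.* **Step 1: polynomial approximation.** For $e\in\mathcal E_{z,y}$ and $v\in P_z$, put
$$\Phi_v(e)=C_\ell\int_{S(P_z)}(u\cdot v)^{2\ell+2}\varphi_u(e)\,du,$$
where $C_\ell$ makes the kernel have integral one when $|v|=1$. This is a homogeneous polynomial of degree $2\ell+2$ in $v$. For unit $v$ it equals $x$ on the standard part.

As $\ell\to\infty$, the kernel concentrates at $u=\pm v$. Since $\varphi$ is even, $\Phi_v\to\varphi_v$ together with first derivatives along the fibres of $\mathcal E$. By compactness, the convergence is uniform in $e$ and in unit $v$. Fix $\ell$ so large that $\Phi_v$ is a local diffeomorphism on each fibre for every unit $v$.

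**Step 2: linearization.** Let $\mathcal Q_z$ be the space of homogeneous polynomial maps $P_z\to\mathbb R^d$ of degree $2\ell+2$. For $r$ large in terms of $c,d,\ell$, we construct:

- real linear maps $T(v):N_z\to\mathbb K^r$, linear in $v\in P_z$, whose $j$-th component depends only on $y_1,\dots,y_{j-1}$;
- vector bundle maps $\pi:N\to\underline{\mathbb R}^d$ and $\mathcal R:\mathcal Q\to\operatorname{Hom}_{\mathbb R}(P,\mathbb K^r)$.

With $M=M_0-T$, they will satisfy
$$\pi\,M(v)^{-1}\bigl(\mathcal R(Q)v\bigr)=Q(v)\qquad(Q\in\mathcal Q_z,\ v\in S(P_z)).\tag{1}$$
Note that $M_0(v)-sT(v)$ is invertible for all $s\in\mathbb R$ and $v\ne0$, because it is block triangular with invertible diagonal blocks.

Consider a pair $(i,\mu)$, where $1\le i\le d$ and $\mu$ is a monomial of degree $2\ell+2$ in the real coordinates of $U$. Write it as a product of coordinates,
$$\mu=\lambda_0\lambda_0'\lambda_1\lambda_1'\cdots\lambda_\ell\lambda_\ell'.$$
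Reserve for each pair its own block of $\ell+1$ consecutive summands of $N$, and let $r_0$ be the total number reserved. Relabel the coordinates of this block as $y_0,\dots,y_\ell\in P_z$, and set
$$(M(v)y)_0=\langle y_0,v\rangle,\qquad (M(v)y)_j=\langle y_j,v\rangle-\lambda_j(v)\lambda'_{j-1}(y_{j-1})\quad(j\ge1).$$
On unreserved summands put $M=M_0$. Let $\pi(y)$ be the sum over all blocks of $\lambda'_\ell(y_\ell)\mathbf e_i$, where $\mathbf e_i$ is the $i$-th basis vector of $\mathbb R^d$.

Let $b_{i\mu}(v)\in\mathbb K^r$ have entry $\lambda_0(v)$ in the first place of the block $(i,\mu)$ and zero elsewhere. For unit $v$ and real $s$, the solution $y\in P_z$ of $\langle y,v\rangle=s$ is $y=sv$. Hence the solution of $M(v)y=b_{i\mu}(v)$ vanishes outside the block, and in the block it is
$$y_j=(\lambda_0\lambda_0'\cdots\lambda_{j-1}\lambda'_{j-1}\lambda_j)(v)\,v.$$
Thus $\pi M(v)^{-1}b_{i\mu}(v)=\mu(v)\mathbf e_i$.

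The restrictions of the $\mu\mathbf e_i$ span every $\mathcal Q_z$. Splitting this surjection of vector bundles, write $Q=\sum a_{i\mu}(Q)\mu\mathbf e_i$, with the $a_{i\mu}$ smooth and fibrewise linear. Then $\mathcal R(Q)=\sum a_{i\mu}(Q)b_{i\mu}$ satisfies (1).

By (1), $\pi$ is surjective. Put $Z=\ker\pi$ and choose a splitting. We write points of $N$ as $(w,x)$, with $w\in Z$ and $\pi(w,x)=x$.

**Step 3: joining $M$ to the Hopf fibration.** For any $\eta>0$ there is a smooth $\tau:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$, vanishes for large arguments, and satisfies $|s\tau'(s)|\le\eta$. Put
$$\Gamma_1(y)v=\bigl(M_0(v)-\tau(|y|)T(v)\bigr)y.$$
For unit $v$, its derivative in $y\in N_z$ differs from $M_0(v)-\tau(|y|)T(v)$ by at most $\eta\|T(v)\|$. By compactness, this derivative is always invertible if $\eta$ is small. Fix such an $\eta$.

**Step 4: inserting the twist.** Let $\bar x(e)$ be the average of $\varphi_v(e)$ over $v\in S(P_z)$. Define
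$$b(e)=\mathcal R\bigl(v\mapsto\Phi_v(e)-|v|^{2\ell+2}\bar x(e)\bigr).$$
On the standard part, $\bar x=x$ and $b=0$.

Now fix $f$ and pull these functions back to $E_f$. For $e\in E_f$ over $w\in Z$, and for $\varepsilon>0$, put
$$\Gamma_2(e)v=M(v)\bigl(w,\varepsilon\bar x(e)\bigr)+\varepsilon\,b(e)v.$$
This is linear in $v$. For unit $v$, equation (1) gives
$$M(v)^{-1}\Gamma_2(e)v=\bigl(w+\varepsilon\zeta(e,v),\ \varepsilon\Phi_v(e)\bigr),\tag{2}$$
where $\zeta(e,v)$ is the $Z$-component of $M(v)^{-1}b(e)v$. The function $\zeta$ is smooth, compactly supported and independent of $\varepsilon$.

By Step 1, $e\mapsto(w,\Phi_v(e))$ is a local diffeomorphism $(E_f)_z\to Z_z\times\mathbb R^d$. For small $\varepsilon$, the same is true of
$$e\mapsto(w+\varepsilon\zeta(e,v),\Phi_v(e)),$$
simultaneously for all $z$ and all unit $v$. Fix such an $\varepsilon$. By (2), $e\mapsto\Gamma_2(e)v$ is a local diffeomorphism.

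Choose a compact disc bundle $C\subset N$ such that $E_f$ is standard outside its interior. Choose $\delta>0$ so small that $L(w,x)=(\delta w,\delta\varepsilon x)$ maps $C$ into $\{|y|<1\}$. The map $L$ is the time-one flow of a vertical vector field. Cutting off that field gives a compactly supported diffeomorphism $\tilde L$ of $N$ over $B$ that equals $L$ near $C$.

Near $\partial C$ we have
$$\delta\,\Gamma_2(y)v=M(v)Ly=\Gamma_1(\tilde Ly)v.$$
Define $\Gamma=\Gamma_1\circ\tilde L$ on $N\setminus C$, and $\Gamma=\delta\Gamma_2$ on the rest of $E_f$. This map satisfies the hypotheses of Lemma 1. ∎

We record two properties of the construction.

**Topological type.** By the Alexander trick, the group of homeomorphisms of a disc fixing its boundary is contractible. Hence $E_f\to Z$ is topologically trivial relative to infinity. This gives a homeomorphism
$$\theta_f:X_f\to\mathbb{KP}^n$$
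that maps $E_f$ to $N$ over $Z$ and is the identity near $\mathbb{KP}^{r-1}$.

For $e\in(E_f)_z$, projection to $U$ identifies both $\xi_e$ and the tautological line at $\theta_f(e)$ with $P_z$. The resulting isomorphism is the identity outside a compact subset of $E_f$. So $\xi$ is the pullback of the tautological bundle by $\theta_f$, and the fibration is topologically equivalent to the Hopf fibration.

A straight-line homotopy in $\mathbb R^d$ joins $\theta_f$ to the smooth map $\bar\theta_f$ given on $E_f$ by $e\mapsto(w,\bar x(e))$.

**Closeness to the Hopf fibration.** The linear map $\mathrm{id}_U\oplus\sigma\,\mathrm{id}$, for $\sigma>0$, preserves the Hopf fibration and replaces $\Gamma$ by $\sigma\Gamma$. The non-Hopf fibres form a compact family, so each then lies within $O(\sigma)$ of some $P_z$. Thus the fibrations converge uniformly to the Hopf fibration as $\sigma\to0$.

## 3. Twisting data from periodic families

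A homotopy equivalence $\theta:X\to M$ of closed smooth manifolds has a normal invariant $\nu(X,\theta)\in[M,G/O]$. We use the following standard facts [W, MM].

- It depends only on $(X,\theta)$ up to diffeomorphism and homotopy. It vanishes for diffeomorphisms, and is natural under diffeomorphisms of $M$.
- Its restriction to a submanifold of $M$ is the normal invariant of the transverse preimage.
- For a homotopy sphere $\Sigma\in\Theta_j=\pi_j(PL/O)$, with $j\ge6$, the standard map $M\#\Sigma\to M$ has normal invariant $q^*\nu(\Sigma)$. Here $q:M\to S^j$ collapses onto the top cell, and $\nu(\Sigma)$ is the image of $\Sigma$ in $\pi_j(G/O)$.

For $x\in\pi_j^s=\pi_j(SG)$, write $[x]$ for its image in $\pi_j(G/O)$.

A class $\gamma\in\pi_j(B\mathcal D_d)$ determines a homotopy sphere $\Sigma_\gamma\in\Theta_{j+d}$: replace $D^j\times\mathbb R^d\subset S^{j+d}$ by the bundle that $\gamma$ classifies. For $d\ge5$, Morlet's theorem gives
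$$B\mathcal D_d\simeq\Omega_0^d(PL_d/O_d).$$
Under this equivalence, $\gamma\mapsto\Sigma_\gamma$ is induced by $PL_d/O_d\to PL/O$ ([BL, Theorem 4.4], [CS, §2.1]). Sign conventions will not matter.

Let $p$ be an odd prime, and let $V(1)=S/(p,v_1)$ be the Smith–Toda spectrum. It is finite, its homology is $p$-torsion, and its $K$-theory vanishes. A *periodic family* is a sequence
$$x_t=g\circ\chi^t\circ\iota\in\pi_*^s,$$
where $\iota\in\pi_*V(1)$, the map $\chi:\Sigma^bV(1)\to V(1)$ has degree $b>0$, and $g:\Sigma^aV(1)\to S^0$ is a stable map.

**Lemma 3.** *Given a periodic family and an integer $i\ge1$, there are an integer $d$, a finite connected pointed complex $W$, and a map $u:\Sigma^iW\to B\mathcal D_d$ with the following property. For every large $t$ there is a map*
$$\gamma_t:S^{|x_t|-d-i}\to W$$
*such that the homotopy sphere determined by $u\circ\Sigma^i\gamma_t$ has normal invariant $\pm[x_t]$.*

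*Proof.* For all large $j$, choose finite complexes $F_j$ with suspension spectrum $\Sigma^jV(1)$ and with $F_{j+1}=\Sigma F_j$. By the Freudenthal theorem, we may assume that $\chi$ and $\iota$ are realized by maps into these spaces, compatibly with suspension.

Choose $t_1$ so that $j=a+t_1b$ is large. The stable map $g\chi^{t_1}$ is adjoint to a map $F_j\to Q_0S^0\simeq SG$.

Sullivan's equivalence $(G/PL)_{(p)}\simeq BSO_{(p)}$ [MM, Chapter 4] gives $[F_j,G/PL]=0$, since $F_j$ has $p$-torsion reduced homology and trivial reduced $K$-theory. So the composite $F_j\to G/O$ lifts to $PL/O$. Since $F_j$ is finite, it lifts further to $PL_d/O_d$ for some $d\ge5$.

Now choose $t_2\ge t_1$ so large that $W=F_{a+t_2b-d-i}$ is defined. Let $u$ be adjoint, under Morlet's equivalence, to
$$\Sigma^{d+i}W=F_{a+t_2b}\xrightarrow{\ \chi^{t_2-t_1}\ }F_j\longrightarrow PL_d/O_d.$$
For $t\ge t_2$, take $\gamma_t=\chi^{t-t_2}\iota$. ∎

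**Proposition 4.** *Let $x_t$ be a periodic family at $p$. Let $\kappa:\Sigma^s\mathbb{KP}^c\to S^k$ be a stable map with $\kappa\circ\Sigma^sh=0$, and let $\kappa_0\in\pi_s^s$ be its restriction to the bottom cell. Suppose that $s+|x_t|=km$, and put $r=m-1$ and $n=r+c$. Assume one of the following:*

1. *$\mathbb K=\mathbb C$ and $c\le p-2$;*
2. *$\mathbb K=\mathbb H$, $c=1$, $p=3$ and $3\mid r$.*

*If $t$ is large, there is an integer $e$ prime to $p$ with the following property. For every integer $j$, some great sphere fibration given by Theorem 2 has base $X_f$ satisfying*
$$\nu(X_f,\theta_f)\big|_{\mathbb{KP}^m}=je\;q^*[x_t\kappa_0].$$

*Proof.* **The datum.** The sphere $S(U)$ has odd dimension, so $S(U)\to\mathbb{RP}(U)$ is a stable equivalence after inverting $2$. After multiplying $\kappa$ by a power of $2$, which we absorb into $e$, we may therefore assume $\kappa\circ\Sigma^s\bar h=0$.

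For large $A$, represent $\kappa$ by a map of spaces $B\wedge S^{A+s}\to S^{k+A}$ whose composite with $\bar h\wedge1$ is nullhomotopic. Apply Lemma 3 with $i=k+A$. Let $Y$ be a compact manifold with boundary homotopy equivalent to $S^{A+s}\wedge W$. Consider
$$B\times Y\longrightarrow B\wedge S^{A+s}\wedge W\xrightarrow{\kappa\wedge1}S^{k+A}\wedge W\xrightarrow{u}B\mathcal D_d.\tag{3}$$
Its pullback to $\mathbb{RP}(U)\times Y$ is nullhomotopic relative to $\mathbb{RP}(U)\times\{y_0\}$. By collapsing a small ball in $Y$, we may take both the map and the nullhomotopy to be constant near $y_0$.

Smoothing the corresponding bundle and trivialization gives a twisting datum. **This datum does not depend on $t$.** So $r\ge r_0$ for large $t$, and Theorem 2 supplies a bundle $Z\to B$ of rank
$$K=kr-d=(A+s)+(|x_t|-d-i).$$

**The map $f$.** The Thom space $Z^+$ has one cell in each dimension $K,K+k,\dots,K+kc$. We claim that there is a map $\rho:Z^+\to S^K$ whose degree on the bottom cell is prime to $p$. For large $t$ this is a stable problem.

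In case (1), extend over one cell at a time. The obstructions lie in $\pi_1^s,\pi_3^s,\dots,\pi^s_{2c-1}$. These groups are finite of order prime to $p$, since $2c-1<2p-3$. Multiplying the map by their orders removes the obstructions.

In case (2), the attaching map is $J(Z)=rJ(P)\in\pi_3^s=\mathbb Z/24$. Its order divides $8$, because $3\mid r$. This proves the claim.

Let $f$ be a smooth representative, equal to $y_0$ near infinity, of
$$Z^+\xrightarrow{j\rho}S^K\xrightarrow{\Sigma^{A+s}\gamma_t}S^{A+s}\wedge W\simeq Y.$$

**The normal invariant.** Take $\mathbb{KP}^m=\mathbb P(\mathbb K^2\oplus\mathbb K^r)$. Its intersection with $N$ is $N|_{\mathbb{KP}^1}$. The map $\bar\theta_f$ commutes with the submersions to $B$ and is the identity near $\mathbb{KP}^{r-1}$, so it is transverse to $\mathbb{KP}^m$. The preimage is the manifold obtained by the same construction over $Z_1=Z|_{\mathbb{KP}^1}$.

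By (3), the bundle over $Z_1$ is classified by
$$Z_1^+\xrightarrow{(\mathrm{pr},\,j\rho)}S^k\wedge S^K\xrightarrow{\kappa_0\wedge\gamma_t}S^{k+A}\wedge W\xrightarrow{u}B\mathcal D_d.$$
By the Thom isomorphism, the first map has degree $\pm j\deg\rho$ on the top cell. By Hopf's theorem, it is homotopic to that multiple of the collapse onto the top cell.

The bundle may therefore be taken to be trivial outside a disc in $Z_1$. So the preimage is $\mathbb{KP}^m\#\Sigma_\gamma$, with its standard map to $\mathbb{KP}^m$ up to homotopy, where
$$\gamma=\pm j\deg\rho\cdot\bigl(u\circ\Sigma^{k+A}\gamma_t\circ(\kappa_0\wedge1)\bigr).$$
Precomposition in $\pi_*(SG)$ is multiplication in $\pi_*^s$. Lemma 3 now gives $\nu(\Sigma_\gamma)=\pm j\deg\rho\,[x_t\kappa_0]$, as required. ∎

## 4. The normal invariants are nonzero

We use two known periodic families.

**(F1)** For $p\ge5$, Smith's elements $\beta_t$ form a periodic family. They have order $p$, degree $2(p^2-1)t-2p$, and Adams–Novikov filtration exactly two [Sm, MRW].

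**(F2)** At $p=3$, the $v_2^9$ self-map of $V(1)$ gives the periodic family $\beta_{9t+1}$, of degree $144t+10$ [BP]. These elements have nonzero image in $\pi_*tmf_{(3)}$ [BS].

In $\pi_*tmf_{(3)}$, the group in degree $144t+10$ is $\mathbb Z/3$, generated by $\Delta^{6t}\beta_1$, and $\Delta^{6t}\beta_1^4\ne0$ [Ba]. So $\beta_1^3\beta_{9t+1}$ also has nonzero image.

**Proposition 5.**

*(a) For $p\ge5$ and $m=(p^2-1)t-p$, the class $q^*[\beta_t]\in[\mathbb{CP}^m,G/O]$ has order $p$.*

*(b) For $p=3$ and $m=36t+10$, the class $q^*[\beta_1^3\beta_{9t+1}]\in[\mathbb{HP}^m,G/O]$ is nonzero, and its order is a power of $3$.*

*Proof.* Let $x$ be the stable class in question. There is an exact sequence of groups
$$[\mathbb{KP}^m,SO]\to[\mathbb{KP}^m,SG]\to[\mathbb{KP}^m,G/O].$$
The first is a finite 2-group, because $\mathbb{KP}^m$ has only even-dimensional cells. Since $x$ has odd order, it suffices to show that $x\circ q$ is stably essential.

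Suppose it is not. By the cofibre sequence of the top cell,
$$x=y\circ\Sigma h'\tag{4}$$
for a stable map $y:\Sigma\mathbb{KP}^{m-1}\to S^0$, where $h':S^{km-1}\to\mathbb{KP}^{m-1}$ is the attaching map. From now on we localize at $p$.

**(a)** There is a splitting of spaces
$$Q_0S^0\simeq\operatorname{Im}J\times\operatorname{Cok}J,$$
and $\operatorname{Im}J$ has homotopy only in odd degrees [MM, Chapter 5]. The space $\operatorname{Cok}J$ has trivial reduced $K$-homology [HS].

Regard $y$ as a map into this product. Since $x$ has even degree, replacing the first component of $y$ by the constant map preserves (4). So we may assume that $y$ factors through a $K$-acyclic spectrum.

We show that $y$ then has Adams–Novikov filtration at least two. Let $F$ be the Spanier–Whitehead dual of $\mathbb{CP}^{m-1}$, so that $y\in\pi_1F$. Let $F'=F\cup_ye^2$. Both spectra have only even cells.

Write $L_K$ for localization at $p$-local $K$-theory. The class $y$ vanishes in $\pi_1L_KF=[\Sigma\mathbb{CP}^{m-1},L_KS^0]$. So some element of $\pi_2L_KF'$ has degree one on the new cell. Localization does not change rational homotopy or $K$-homology. We therefore get a class $z\in\pi_2F'\otimes\mathbb Q$, of degree one on the new cell, whose $K$-theory Hurewicz image is integral.

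The Hattori–Stong theorem [Ht] says that
$$MU_*F'\to K_*(MU\wedge F')$$
is a split injection of abelian groups. (It applies because $MU\wedge F'$ is a wedge of suspensions of $MU$.) Hence the $MU$-Hurewicz image of $z$ is integral too. This image is primitive, so it splits the extension of comodules
$$0\to MU_*F\to MU_*F'\to MU_*S^2\to0.$$
The class of this extension is the representative of $y$ on the Adams–Novikov 1-line. So $y$ has filtration at least two.

The map $h'$ has filtration at least one, by parity. By (4), $\beta_t$ has filtration at least three. This contradicts (F1).

**(b)** We show that the reduced $tmf$-cohomology of $\mathbb{HP}^{m-1}$ vanishes in odd degrees. Then (4) forces $x$ to have zero image in $\pi_*tmf$, a contradiction.

Since $3\mid m-1$, the space $\mathbb{HP}^{m-1}$ has a filtration with quotients $\mathbb{HP}^{3j+3}/\mathbb{HP}^{3j}$. For a generator $w$ of $H^4(\mathbb{HP}^{\infty};\mathbb F_3)$, we have $\mathcal P^1w^i=\pm i\,w^{i+1}$. So the dual of each quotient is an even suspension of a complex
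$$T=S^0\cup_{\alpha_1}e^4\cup e^8$$
in which both operations $\mathcal P^1$ are nonzero.

The group $\pi_7(tmf\wedge C\alpha_1)$ injects into $\pi_3tmf=\mathbb Z/3$, because $\pi_7tmf=0$. Hence $tmf\wedge T$ is the same for all such $T$. By [Mat], it is equivalent to $tmf_1(2)$, whose homotopy $\mathbb Z_{(3)}[a_2,a_4]$ lies in even degrees. Induction on the filtration proves the vanishing. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** Put $m=(p^2-1)t-p$ and $c=n-m+1$, so that $1\le c\le p-2$.

There is a stable map $\mathbb{CP}^{c+1}\to S^2$ whose degree on the bottom cell is prime to $p$. Indeed, the obstructions lie in $\pi_1^s,\dots,\pi^s_{2c-1}$, which have order prime to $p$. Let $\kappa$ be its restriction to $\mathbb{CP}^c$. Then $\kappa h=0$, because $h$ attaches the top cell of $\mathbb{CP}^{c+1}$.

Apply Proposition 4 with $s=0$ and $x_t=\beta_t$. Only finitely many $c$ occur, so one lower bound on $t$ serves for all of them. We obtain great circle fibrations with bases $(X_j,\theta_j)$ such that
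$$\nu(X_j,\theta_j)\big|_{\mathbb{CP}^m}=je\,q^*[\beta_t],\qquad p\nmid e.$$

Suppose $\psi:X_j\to X_{j'}$ is a diffeomorphism. Maps from a $2n$-dimensional complex to $\mathbb{CP}^n$ are classified by $H^2$. So $\theta_{j'}\psi$ is homotopic either to $\theta_j$ or to $\theta_j$ followed by complex conjugation. Conjugation preserves $\mathbb{CP}^m$ and acts on the image of $q^*$ by $\pm1$. Proposition 5(a) gives $j'\equiv\pm j\pmod p$.

Hence $X_0,X_1,\dots,X_{(p-1)/2}$ are pairwise non-diffeomorphic. The density statement follows from Lemma 6 below, applied to primes $p\ge2R$. ∎

**Proof of Theorem B.** Take $\mathbb K=\mathbb H$, $c=1$, $p=3$ and $x_t=\beta_{9t+1}$. Let $s=30$ and $\kappa=\beta_1^3$. The 3-primary part of the Hopf map $h:S^7\to S^4$ is $\pm\alpha_1$. So Toda's relation $\alpha_1\beta_1^3=0$ (see [R]) gives $\kappa\circ\Sigma^{30}h=0$.

Here $n=m=36t+10$, and $r=36t+9$ is divisible by $3$. For large $t$, Propositions 4 and 5(b) give a great 3-sphere fibration with $\nu(X,\theta)\ne0$. Its bundle of 4-planes is $\theta^*H$, where $H$ is the tautological bundle of $\mathbb{HP}^n$.

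A smooth equivalence with the Hopf fibration would induce a diffeomorphism $\psi:X\to\mathbb{HP}^n$, covered by an isomorphism of smooth $S^3$-bundles. Hatcher's theorem $\operatorname{Diff}(S^3)\simeq O(4)$ [Hat] would then give $\theta^*H\cong\psi^*H$ as real vector bundles.

Since $X$ is 3-connected, oriented 4-plane bundles over it are classified by maps to $B\mathrm{Spin}(4)=\mathbb{HP}^\infty\times\mathbb{HP}^\infty$. Reversing orientation exchanges the factors. Our two bundles correspond to $(\theta,*)$ and $(\psi,*)$, and $\theta$ is essential. So $\theta\simeq\psi$ as maps to $\mathbb{HP}^\infty$, and hence as maps to $\mathbb{HP}^n$ by cellular approximation. This forces $\nu(X,\theta)=0$, a contradiction. ∎

## 6. Density

For a prime $p\ge5$, put $q_p=p^2-1$. Let $A_p$ be the set of integers congruent modulo $q_p$ to one of $-p,\dots,-3$. It has density $\delta_p=(p-2)/q_p$.

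**Lemma 6.** *For every $p_0$, finite unions of the sets $A_p$ with $p\ge p_0$ have density arbitrarily close to one.*

*Proof.* For $p<p'$, write $g=\gcd(q_p,q_{p'})$. Counting compatible pairs of residues gives
$$\operatorname{dens}(A_p\cap A_{p'})\le(p-2)\Bigl(\frac{p'-2}{g}+1\Bigr)\frac{g}{q_pq_{p'}}=\delta_p\delta_{p'}+\delta_p\frac{g}{q_{p'}}.\tag{5}$$
Call $p$ *bad* if $q_{p'}/g\le p^{1/4}$ for some prime $p'>p$, and *good* otherwise.

*Bad primes are rare.* Let $p\in[T,2T]$ be bad, and put $a=q_p/g$ and $a'=q_{p'}/g$. Then $a<a'\le(2T)^{1/4}$ and
$$\Bigl(\frac{p'}{p}\Bigr)^2=\frac{a'}{a}-\frac{a'-a}{ap^2}.$$
Suppose $p_1<p_2$ in $[T,2T]$ give the same pair $(a,a')$. The corresponding ratios $p_i'/p_i$ are distinct and greater than one, so
$$\frac1{4T^2}\le\Bigl|\frac{p_1'}{p_1}-\frac{p_2'}{p_2}\Bigr|\le a'\Bigl(\frac1{p_1^2}-\frac1{p_2^2}\Bigr)\le\frac{2a'(p_2-p_1)}{T^3}.$$
Each pair $(a,a')$ therefore accounts for at most $8a'+1$ primes. So $[T,2T]$ contains $O(T^{3/4})$ bad primes. It follows that $\sum\delta_p$ converges over the bad primes, and hence diverges over the good ones.

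*For good $p$, the sum $\sum_{p'>p}g/q_{p'}$ is bounded.* Group its terms by the divisor $g$ of $q_p$ and by the residue of $p'$ modulo $g$. That residue is a square root of $1$, so there are at most $2\tau(q_p)^2$ groups, where $\tau$ counts divisors.

In each group, the first term is less than $p^{-1/4}$. The primes in the group are at least $g$ apart, so the other terms total at most
$$\int_p^\infty\frac{dx}{x^2-1}\le\frac1{p-1}.$$
Since $\tau(q)=O(q^{1/16})$, the whole sum is at most an absolute constant $C$.

Now take a finite set of good primes $p\ge p_0$. Put $S=\sum1_{A_p}$ and $\mu=\sum\delta_p$, summed over this set. The periodic function $S$ has mean $\mu$, and by (5) its variance is at most $(1+2C)\mu$. By Chebyshev's inequality, the set $\{S=0\}$ has density at most $(1+2C)/\mu$. We can make $\mu$ arbitrarily large. ∎

## 7. A remark on hypersurface equations

Theorem A contradicts the statement about great circle fibrations that is quoted in [M1]. Its use there is easily repaired.

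It serves to identify a compact connected complex $n$-fold $E_m$, with a line bundle $\Xi$, as $(\mathbb{CP}^n,\mathcal O(1))$. It is shown in [M1] that the circle bundle of $\Xi^*$ is a sphere, and that the sections of $\Xi$ immerse $E_m$ in a projective space. The Gysin sequence gives $c_1(\Xi)^n=\pm1$. So the image of the immersion has degree one, and is a linear $\mathbb{CP}^n$. The immersion is then a covering of $\mathbb{CP}^n$, and hence a biholomorphism.

## References

[AB] M. Atiyah, R. Bott, *On the periodicity theorem for complex vector bundles*, Acta Math. 112 (1964).

[Ba] T. Bauer, *Computation of the homotopy of the spectrum tmf*, Geom. Topol. Monogr. 13 (2008).

[BL] D. Burghelea, R. Lashof, *The homotopy type of the space of diffeomorphisms I*, Trans. Amer. Math. Soc. 196 (1974).

[BP] M. Behrens, S. Pemmaraju, *On the existence of the self map $v_2^9$ on the Smith–Toda complex $V(1)$ at the prime 3*, Contemp. Math. 346 (2004).

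[BS] E. Belmont, K. Shimomura, *Beta families arising from a $v_2^9$ self map on $S/(3,v_1^8)$*, arXiv:2109.01059.

[CGN] P. Cahn, H. Gluck, H. Nuchi, *Deformation and extension of fibrations of spheres by great circles*, arXiv:1502.03428; see also Algebr. Geom. Topol. 18 (2018).

[CS] D. Crowley, T. Schick, *The Gromoll filtration, KO-characteristic classes and metrics of positive scalar curvature*, arXiv:1204.6474.

[CSS] D. Crowley, T. Schick, W. Steimle, *Harmonic spinors and metrics of positive curvature via the Gromoll filtration and Toda brackets*, arXiv:1612.04660.

[GW] H. Gluck, F. Warner, *Great circle fibrations of the three-sphere*, Duke Math. J. 50 (1983).

[GWY] H. Gluck, F. Warner, C. T. Yang, *Division algebras, fibrations of spheres by great spheres and the topological determination of space by the gross behavior of its geodesics*, Duke Math. J. 50 (1983).

[Har] M. Harrison, *Skew and sphere fibrations*, arXiv:2203.16412.

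[Hat] A. Hatcher, *A proof of the Smale conjecture*, Ann. of Math. 117 (1983).

[HKX] Y. Hou, H. J. Kong, Z. Xu, *Exotic smooth structures on complex projective spaces*, arXiv:2611.08406.

[HS] L. Hodgkin, V. Snaith, *The K-theory of some more well-known spaces*, Illinois J. Math. 22 (1978).

[Ht] A. Hattori, *Integral characteristic numbers for weakly almost complex manifolds*, Topology 5 (1966).

[M1] B. McKay, *Analogues of complex geometry*, arXiv:math/0107073.

[M2] B. McKay, *The Blaschke conjecture and great circle fibrations of spheres*, Amer. J. Math. 126 (2004); revised as arXiv:math/0112027.

[M3] B. McKay, *Summary of progress on the Blaschke conjecture*, arXiv:1309.1326, revised version.

[Mat] A. Mathew, *The homology of tmf*, Homology Homotopy Appl. 18 (2016).

[MM] I. Madsen, R. J. Milgram, *The classifying spaces for surgery and cobordism of manifolds*, Princeton University Press, 1979.

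[MRW] H. Miller, D. Ravenel, W. S. Wilson, *Periodic phenomena in the Adams–Novikov spectral sequence*, Ann. of Math. 106 (1977).

[O] OpenAI, *The metric Blaschke theorem*, preprint, 2026, github.com/openai/math.

[R] D. Ravenel, *Complex cobordism and stable homotopy groups of spheres*, 2nd ed., AMS Chelsea, 2004.

[Sm] L. Smith, *On realizing complex bordism modules*, Amer. J. Math. 92 (1970).

[So] K. Song, *Blaschke conjecture and complex geometry*, arXiv:2609.23822.

[W] C. T. C. Wall, *Surgery on compact manifolds*, 2nd ed., Amer. Math. Soc., 1999.

[Y] C. T. Yang, *Smooth great circle fibrations and an application to the topological Blaschke conjecture*, Trans. Amer. Math. Soc. 320 (1990).
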